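\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}

\title[Whitney Regularity of Real Analytic Sets]{Whitney Regularity of Real Analytic Sets:\\ Local Betti Numbers, Base Change and Generic Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For complex analytic sets, Whitney's condition $(b)$ is equivalent to Verdier's condition $(w)$, is detected by local Euler characteristics, and passes to generic sections. This article gives real counterparts of the first two theorems and disproves the real version of the third.

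We prove that a subanalytic stratification is Whitney regular if and only if small off-centre balls meet the closures of the strata in sets of Euler characteristic one, and if and only if it is $(a)$-regular and becomes Verdier regular along each stratum after an analytic base change. The base change comes from a parametrization argument for infinite families of covectors.

We then give a Whitney stratified sextic in $\R^5$ whose generic hyperplane sections through a stratum are not Whitney regular. So $(b)$ does not imply $(b^*)$, which settles a problem left open by Navarro Aznar and Trotman in 1981. Averaged local Betti numbers, and in particular the local Vitushkin variations, are nevertheless H\"older continuous along Whitney strata.
\end{abstract}

\maketitle

Complex equisingularity rests on theorems of B.~Teissier \cite{T82} and of L\^e D.~T. and B.~Teissier \cite{LT}. For a complex analytic stratification, Whitney regularity is equivalent to Verdier regularity. It is also equivalent to the constancy of the local Euler characteristics of generic affine sections. Finally it satisfies $(b^*)$: it is inherited by generic sections containing the small stratum. Teissier had listed this last property among the requirements for a good notion of equisingularity \cite{T75}.

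Much work has gone into a real version of this theory. Condition $(w)$ still implies $(b)$ \cite{K,V}, but the converse is false \cite{BT}. V.~Navarro Aznar and D.~Trotman \cite{NT} proved that $(w)$ passes to generic sections, and that $(b)$ does when the small stratum is a curve. Whether $(b)$ implies $(b^*)$ in general was studied further in \cite{OT86} and is recorded as unknown in \cite{JNT}, which also reports R.~Thom's request for a better understanding of the gap between $(b)$ and $(w)$. On the numerical side, G.~Comte and M.~Merle \cite{C,CM} showed that the density and the local Lipschitz--Killing invariants are continuous along Verdier strata. G.~Valette and N.~Nguyen \cite{Va,NV} extended this to Whitney strata. With equisingularity in view, L.~Alberti \cite{A} bounded the local Betti numbers of generic sections by the multiplicity, under hypotheses on the tangent cone.

We first prove two characterizations of real Whitney regularity (theorem \ref{thm:main}, proved in section \ref{sect:proof}). One is by Euler characteristics of small balls. Its closest predecessor is Trotman's characterization by submersivity of all $C^1$ tubular projections \cite{Tr}. The other says that, given condition $(a)$, the whole difference between $(b)$ and $(w)$ is a change of parameters on the small stratum. When that stratum is a curve, this amounts to Kuo's ratio test with an exponent \cite{K,OT02}. In higher dimension we adapt the maximizing curve argument from the proof of the Yomdin--Gromov lemma \cite{G,PW}.

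We then show in section \ref{sect:opt} that the base change cannot always be chosen finite, and that $(b)$ does not imply $(b^*)$, even for real algebraic hypersurfaces (theorem \ref{thm:opt}).

Finally, section \ref{sect:appl} applies the base change to local Betti numbers. The continuity theorems quoted above concern invariants built from the Euler characteristic. We obtain H\"older continuity for the average of any topological invariant of local affine sections (theorem \ref{thm:cont}).

\section{Statement of Main Results}

\subsection{Regularity Conditions}
Our conventions are the following.
\begin{itemize}
\item $X$ is a closed subanalytic subset of an open set of $\R^n$. A \emph{stratification} $\Sigma$ of $X$ is a locally finite partition into connected subanalytic analytic submanifolds which satisfies the frontier condition.
\item $B(c,r)$ is the closed ball with centre $c$ and radius $r$, and $\chi$ is the Euler characteristic.
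\item \emph{Definable} means globally subanalytic. Our statements are local, so the sets involved may be taken definable. We use cell decomposition, definable choice and Hardt triviality. We also use the fact that a definable function of $r>0$ tending to $0$ with $r$ is $O(r^e)$ for some $e>0$. See \cite{DM} for all of these.
\end{itemize}

Let $Y$ be a stratum of dimension $p$ and let $y_0\in Y$. Choose analytic coordinates $(x,t)\in\R^m\times\R^p$ in which $Y=\{x=0\}$ and $y_0=(0,t_0)$. For a stratum $S\ne Y$ put
\[
N(S)=\{(x,t,\xi,\eta)\ :\ (x,t)\in S,\ (\xi,\eta)\perp T_{(x,t)}S\}.
\]
The usual regularity conditions for $(S,Y)$ at $y_0$ are the following estimates on $N(S)$, as $(x,t)\to y_0$:
\begin{align*}
(a)&\quad |\eta|=o(|\xi|);\\
(b)&\quad |\eta|=o(|\xi|)\ \text{ and }\ \xi\cdot x=o(|x||\xi|);\\
(w)&\quad |\eta|=O(|x||\xi|).
\end{align*}
We call $\Sigma$ a \emph{Whitney stratification} if $(b)$ holds for all pairs at all points.

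Whenever $(a)$ holds, we shrink the coordinate neighbourhood so that $|\eta|\le|\xi|$ on every $N(S)$. The projection $t$ is then a submersion on every stratum.

\subsection{Base Change and Generic Wings}
Let $h:M\to\R^p$ be an analytic map. Since $t|_S$ is a submersion, the set
\[
S_h=\{(x,s):(x,h(s))\in S\}
\]
is a manifold. Its conormal vectors are the pairs $(\xi,\eta\circ dh)$.

\begin{defi}[Verdier Base Change]\label{def:base}
A \emph{Verdier base change at $y_0$} is an analytic map $h:M\to\R^p$, from a compact analytic manifold of dimension $p$, such that:
\begin{enumerate}
\item $h$ has generic rank $p$ on each component of $M$, and $h(M)$ is a neighbourhood of $t_0$;
\item all the pairs $(S_h,\{0\}\times M)$ are $(w)$-regular.
\end{enumerate}
Given a Riemannian metric on $M$, the second condition means that there are $C,\varepsilon>0$ with
\begin{equation}\label{eq:w}
|\eta\cdot dh(v)|\le C|x||\xi||v|
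\end{equation}
whenever $v\in T_sM$, $(x,h(s),\xi,\eta)\in N(S)$ and $|x|<\varepsilon$.
\end{defi}

\begin{defi}[Generic Wings \cite{NT}]
Let $P\subset\R^m$ be a linear subspace. A \emph{wing of direction $P$} is a germ at $y_0$ of a $C^1$ submanifold $W\supset Y$ with $T_{y_0}W=P\times\R^p$. We call it \emph{good} for $S$ if it is transverse to $S$ near $y_0$ and $(S\cap W,Y)$ is $(b)$-regular at $y_0$.

The pair $(S,Y)$ is \emph{$(b^*)$-regular} at $y_0$ if, in each Grassmannian of $\R^m$, there is a dense open set of directions all of whose wings are good.
\end{defi}

\subsection{Main Theorem and Its Optimality}

\begin{theorem}[Main Theorem]\label{thm:main}
For a stratification $\Sigma$ of $X$, the following are equivalent.
\begin{enumerate}
\item $\Sigma$ is a Whitney stratification.
\item For all strata $Y\subset\overline S$, all $y_0\in Y$ and all $\delta\in(0,1)$, there is a neighbourhood $V$ of $y_0$ such that
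\[
\chi\big(\overline S\cap B(c,r)\big)=1
\]
whenever $B(c,r)\subset V$ and $B(c,\delta r)$ meets $Y$.
\item $\Sigma$ is $(a)$-regular, and there is a Verdier base change at every point of every stratum.
\end{enumerate}
When they hold, $V$ can be chosen so that the sets in (2) are contractible.
\end{theorem}

\begin{rema}
Unlike the complex criterion, condition (2) tests a whole family of balls. We do not claim that finitely many invariants of the germs $(X,y)$ detect Whitney regularity.
\end{rema}

\begin{coro}\label{cor:wings}
Let $\Sigma$ be a Whitney stratification. If some Verdier base change at $y_0$ has a finite fibre over $t_0$, then every pair $(S,Y)$ is $(b^*)$-regular at $y_0$. The points of $Y$ where $(b^*)$ fails lie locally in a subanalytic set of codimension at least two in $Y$.
\end{coro}

For $\dim Y=1$ this recovers the theorem of \cite{NT}. The next result shows that codimension two is attained.

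\begin{theorem}[Optimality]\label{thm:opt}
Write $x=(u,z)\in\R^2\times\R$, and let $t$ range over the open unit disc of $\R^2$. Let $X$ be the hypersurface
\begin{equation}\label{eq:sextic}
z\big((t_1u_2-t_2u_1)^2+|u|^4\big)=(t\cdot u)\,|u|^4 .
\end{equation}
Stratify it by $Y=\{x=0\}$, by $S=X\cap\{u\ne0\}$, and by the two components of $\{u=0,\ z\neq0\}$.
\begin{enumerate}
\item This is a Whitney stratification.
\item For every $\ell\in\R^2\setminus\{0\}$, the wing $\{z=\ell\cdot u\}$ at the origin is not good for $S$. Hence $(b^*)$ fails, and every Verdier base change at the origin has an infinite fibre over $0$.
\item Every hyperplane containing $Y$ is a limit at the origin of tangent hyperplanes to $S$.
\end{enumerate}
Moreover, for all $p\ge2$ and $2\le d\le m-1$, there is a Whitney stratified real algebraic germ in $\R^{m+p}$ with a pair of strata of dimensions $p+d$ and $p$ which is not $(b^*)$-regular.
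\end{theorem}

In the language of stratified Morse theory \cite{GM}, point (3) says that every covector conormal to $Y$ at the origin is degenerate.

\section{Proof of Main Theorem}\label{sect:proof}

Subsection \ref{ss:balls} proves that (1) and (2) are equivalent. Subsection \ref{ss:dom} contains the parametrization result, from which subsection \ref{ss:base} deduces that (1) and (3) are equivalent. Corollary \ref{cor:wings} is proved in subsection \ref{ss:limits}.

We use Thom's first isotopy lemma in the following form \cite[Part I, \S1.5]{GM}. A proper map from a Whitney stratified set to a manifold, which is the restriction of a smooth map and is a submersion on each stratum, is a locally trivial fibration.

\subsection{The Euler characteristic of small balls}\label{ss:balls}

\begin{proof}[Proof that (1) implies (2)]
Put $\gamma=(1-\delta)/(1+\delta)$. Condition $(b)$ at $y_0$ and the smoothness of $Y$ give an open neighbourhood $V$ of $y_0$ with the following property. For every stratum $S'$ and all distinct $z\in S'\cap V$ and $y\in Y\cap V$, the vector $(z-y)/|z-y|$ is at distance less than $\gamma$ from $T_zS'$.

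Let $B(c,r)\subset V$ and $y\in Y\cap B(c,\delta r)$. The boundaries of the balls
\[
B_\lambda=B\big(y+\lambda(c-y),\lambda r\big),\qquad\lambda>0,
\]
are the level sets $\{g=\lambda\}$ of an analytic submersion $g$ on $\R^n\setminus\{y\}$. If $\nu$ is the outer unit normal to $B_\lambda$ at $z$, then $z-y=\lambda(c-y)+\lambda r\nu$. Hence
\[
\nu\cdot(z-y)\ge\lambda r(1-\delta)\ge\gamma|z-y|.
\]
So $\nu$ is never normal to a stratum at a point of $V$, and $g$ is a submersion on each stratum in $V\setminus\{y\}$.

Choose $\lambda_1>1$ with $B_{\lambda_1}\subset V$. By the isotopy lemma, $g|_{\overline S}$ is a trivial fibration over $(0,\lambda_1)$. Thus $\overline S\cap B(c,r)$ is a topological cone with vertex $y$, and it is contractible.
\end{proof}

\begin{proof}[Proof that (2) implies (1)]
Suppose that $(b)$ fails for $(S,Y)$ at $y_0$. Then for some $a\in(0,1)$ there are points $z\in S$ and $y\in Y$, arbitrarily close to $y_0$, and unit vectors $\nu\perp T_zS$ with $\nu\cdot(y-z)\ge a|y-z|$. Put $r=|y-z|/a$ and $c=z+r\nu$. Then
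\[
|y-c|^2\le a^2r^2-2a^2r^2+r^2=(1-a^2)r^2 .
\]
Fix $\delta$ with $\sqrt{1-a^2}<\delta<1$, take $V$ as in (2), and choose $z$ and $y$ so that $B(c,3r)\subset V$. Then (2) applies to every ball close enough to $B(c,r)$. We will find two such balls with different Euler characteristics.

The Jacobian at $(z,r\nu)$ of the normal exponential map of $S$ is a polynomial in $r$, equal to $1$ at $r=0$. After changing $r$ slightly, and $c$ with it, we may assume that this Jacobian is nonzero. For $c'$ near $c$, the distance to $c'$ then has a nondegenerate critical point $z(c')\in S$ near $z$, and $c'\mapsto z(c')$ is a submersion.

Take a subanalytic Whitney stratification $\Sigma'$ of $\overline S$ compatible with $S$. For $c'$ outside a nowhere dense definable set, $c'\notin\overline S$ and $z(c')$ lies in a stratum open in $S$. The normal bundle of each stratum of $\Sigma'$ has dimension $n$. So, for generic $c'$, the distance to $c'$ has finitely many critical points on these strata in $B(c,2r)$. They are given locally by $C^1$ functions $z_j(c')$ with distinct values.

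The gradient of the critical value $|c'-z_j(c')|$ is the unit vector from $z_j(c')$ to $c'$. The critical value and its gradient therefore determine $z_j(c')$, and two critical values cannot agree on an open set. We may thus choose $c'$ so that they are all distinct.

Let $r'=|c'-z(c')|$. The only critical point at level $r'$ is $z(c')$. It is nondegenerate, and $\overline S$ is a manifold near it. By stratified Morse theory \cite[Part I, Chapter 3]{GM}, for small $\varepsilon$ the set $\overline S\cap B(c',r'+\varepsilon)$ is obtained up to homotopy from $\overline S\cap B(c',r'-\varepsilon)$ by attaching one cell. Their Euler characteristics differ by $\pm1$, which contradicts (2).
\end{proof}

\subsection{Dominating a family of covectors}\label{ss:dom}

\begin{lemma}\label{lem:var}
For a definable family of bounded maps $f_c:I\to\R^N$ on an interval, there is a constant $K$ such that $\int_I|f_c'|\le K\sup_I|f_c|$ for all $c$.
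\end{lemma}

\begin{proof}
After removing a uniformly bounded number of points from $I$, each coordinate of $f_c$ is $C^1$ and monotone on each remaining interval.
\end{proof}

The next proposition is the main step. It concerns a family of covectors $\omega$, possibly infinite over each point $t$. If the family is controlled along curves by a bounded map on its total space, then it is controlled by a bounded map on the base. The parameter $a$ is needed only for the induction.

\begin{prop}\label{prop:dom}
Let $Z$ be a definable set with definable maps
\[
a:Z\to\R^q,\qquad t:Z\to\R^k,\qquad\omega:Z\to\R^k,\qquad F:Z\to\R^N,
\]
where $t$ and $F$ are bounded. Assume that every definable curve $z$ in $Z$ on which $a$ is constant satisfies
\begin{equation}\label{eq:hyp}
|\omega(z)\cdot(t\circ z)'|\le|(F\circ z)'|
\end{equation}
at all but finitely many points.

Then there are a bounded definable map $\sigma$ from $\R^q\times\R^k$ to a Euclidean space, and a dense open definable set $O\subset\R^q\times\R^k$ on which $\sigma$ is $C^1$, such that
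\[
|\omega(z)\cdot v|\le|d_t\sigma(v)|
\]
for all $v\in\R^k$ and all $z\in Z$ with $(a(z),t(z))\in O$. Here $d_t\sigma$ is the differential in the variables $t$ at the point $(a(z),t(z))$.
\end{prop}

\begin{proof}
We use induction on $k$, for all $q$ at once. The case $k=0$ is empty. Write $t=(t_1,\hat t)$ and $\omega=(\omega_1,\hat\omega)$. Let $\Omega$ be the product of $\R^q$ with an open cube containing $t(Z)$. It is enough to construct $\sigma$ on each of finitely many disjoint open definable sets whose union is dense in $\Omega$, and to set $\sigma=0$ elsewhere.

\emph{Step 1: we may assume that $\hat\omega$ is bounded.}
Apply the induction hypothesis with parameters $(a,t_1)$. It gives a bounded definable map $\hat\sigma$ such that
\[
|\hat\omega\cdot\hat v|\le|d_{\hat t}\hat\sigma(\hat v)|
\]
over a dense open subset of $\Omega$. Add $\hat t$ to the components of $\hat\sigma$, so that $d_{\hat t}\hat\sigma$ is injective.

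Pass to a piece on which one fixed minor of order $k-1$ of $d_{\hat t}\hat\sigma$ has the largest absolute value. Let $\tau$ consist of the corresponding $k-1$ components of $\hat\sigma$. By Cramer's rule,
\[
|d_{\hat t}\hat\sigma(\hat v)|\le C|d_{\hat t}\tau(\hat v)|.
\]
The map $(a,t_1,\hat t)\mapsto(a,t_1,\tau)$ is a definable local diffeomorphism, so its fibres have bounded cardinality. After a further subdivision it is a diffeomorphism onto its image.

Restrict $Z$ to the part lying over this piece, use $(t_1,\tau)$ as the new coordinates $t$, and transform $\omega$ as a covector. By the chain rule, both the hypothesis and the conclusion are unchanged. The new coordinates are bounded, and now $|\hat\omega|\le C$ on $Z$.

\emph{Step 2: $\omega_1$ is bounded on generic slices.}
Let $z(a,t_1)$ be any definable choice of a point of $Z$ over $(a,t_1)$, and put $G=(F\circ z,\hat t\circ z)$. The map $G$ is bounded independently of the choice. For each $a$, inequality \eqref{eq:hyp} and Step 1 give
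\begin{equation}\label{eq:section}
|\omega_1(z(a,t_1))|\le C_1\left|\frac{\partial G}{\partial t_1}\right|
\end{equation}
for all but finitely many $t_1$, where $C_1=1+C$.

Let $\mu(a,t_1)\in[0,\infty]$ be the supremum of $|\omega_1|$ over the points of $Z$ above $(a,t_1)$, with $\mu=0$ if there are none. Suppose that $\mu=\infty$ on a nonempty open set. Fix a segment $\{a\}\times I$ of positive length in that set. By definable choice there is a definable family of sections $z_L$ over $I$, indexed by $L\ge1$, with $|\omega_1(z_L)|\ge L$. Integrating \eqref{eq:section} gives
\[
L\,|I|\le C_1\int_I|G_L'|.
\]
By lemma \ref{lem:var} the right side is bounded independently of $L$, which is absurd. Hence $\mu$ is finite outside a nowhere dense definable set.

\emph{Step 3: conclusion.}
Where $0<\mu<\infty$, choose $z(a,t_1)$ definably with $|\omega_1(z)|\ge\mu/2$, and form $G$ as above. Put $G=0$ elsewhere. On a dense open set, $G$ is $C^1$ and $\mu\le2C_1|\partial G/\partial t_1|$. Every point of $Z$ over this set satisfies
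\[
|\omega\cdot v|\le2C_1\left|\frac{\partial G}{\partial t_1}\right||v_1|+C|\hat v|.
\]
Since $G$ does not depend on $\hat t$, we may take for $\sigma$ a large constant multiple of $(G(a,t_1),\hat t)$.
\end{proof}

\subsection{Construction of the base change}\label{ss:base}

Write $x=r\theta$ with $r>0$ and $|\theta|=1$. Along any $C^1$ curve in $N(S)$ we have $\xi\cdot x'+\eta\cdot t'=0$, that is,
\begin{equation}\label{eq:contact}
\xi\cdot\theta'+(\xi\cdot\theta)\frac{r'}{r}+\frac{\eta\cdot t'}{r}=0 .
\end{equation}

\begin{proof}[Proof that (1) implies (3)]
Let $K$ be a small closed ball centred at $t_0$, and let $\varepsilon$ be small. Let $Z$ be the set of points of $\bigcup_{S\neq Y}N(S)$ with $|\xi|=1$, $t\in K$ and $r<\varepsilon$.

Consider the supremum of $|\xi\cdot\theta|$ over the points of $Z$ with a given value of $r$. It is a definable function of $r$. It tends to $0$ with $r$, because $(b)$ holds at every point of the compact set $K$. Hence there are $C,e>0$ with
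\begin{equation}\label{eq:loj}
|\xi\cdot\theta|\le Cr^e\quad\text{on }Z.
\end{equation}
By \eqref{eq:contact}, every definable curve in $Z$ satisfies
\[
\frac{|\eta\cdot t'|}{r}\le|\theta'|+\frac Ce\,|(r^e)'|
\]
at all but finitely many points. So proposition \ref{prop:dom} applies with $q=0$, $\omega=\eta/r$, and $F$ a constant multiple of $(\theta,r^e)$. We obtain a dense open definable subset $O$ of the interior of $K$, and a bounded definable $C^1$ map $\sigma$ on $O$, such that
\begin{equation}\label{eq:sigma}
|\eta\cdot v|\le r\,|d\sigma(v)|
\end{equation}
at all points of $Z$ over $O$.

Let $\Gamma$ be the closure of the graph of $\sigma$. It is a compact subanalytic set of dimension $p$. Hironaka's uniformization theorem states that a closed subanalytic set is the image of an analytic manifold of the same dimension under a proper analytic map \cite[Theorem 0.1]{BM}. Thus $\Gamma$ is the image of an analytic map $(h,g)$ on a compact analytic manifold $M$ of dimension $p$, where $h$ takes values in $K$.

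Discard the components of $M$ on which $h$ has rank less than $p$ everywhere. Their images under $h$ have measure zero. The image of what remains is closed and dense in $K$, so it equals $K$.

Now $h$ is a local diffeomorphism on a dense open set, so $h^{-1}(O)$ is dense in $M$. On $h^{-1}(O)$ we have $g=\sigma\circ h$, and \eqref{eq:sigma} gives
\[
|\eta\cdot dh(v)|\le r\,|dg(v)|\le r\,|v|\max_M\|dg\| .
\]
This is \eqref{eq:w} for $s\in h^{-1}(O)$.

For an arbitrary $s$, take $s_i\to s$ in $h^{-1}(O)$. The projection $t$ is a submersion on $N(S)$. So every point of $N(S)$ over $h(s)$ is a limit of points of $N(S)$ over $h(s_i)$, and \eqref{eq:w} passes to the limit.
\end{proof}

\begin{proof}[Proof that (3) implies (1)]
This is the argument of \cite{K,V}, carried out on $M$. Suppose that $(b)$ fails at $y_0$. Since $(a)$ holds, there are $c>0$ and points of $N(S)$ with $(x,t)\to y_0$, $|\xi|=1$ and $|\xi\cdot\theta|\ge c$.

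Lift the parameters $t$ to the compact manifold $M$. The curve selection lemma gives an analytic arc $(x,s,\xi,\eta)$ of such points, with $t=h(s)$, along which $r\to0$. By \eqref{eq:contact} and \eqref{eq:w},
\[
c\,|r'/r|\le|\theta'|+C|s'|.
\]
The right side is integrable, whereas $\log r\to-\infty$. This contradiction completes the proof of theorem \ref{thm:main}.
\end{proof}

\subsection{Limits of tangent hyperplanes}\label{ss:limits}

Let $\Sigma$ be a Whitney stratification and $h$ a Verdier base change. For $s_0\in M$, let $E(s_0)$ be the set of limits of the pairs $(\theta,\xi)$, where
\[
(r\theta,h(s),\xi,\eta)\in\bigcup_{S\ne Y}N(S),\qquad|\xi|=1,\qquad(r,s)\to(0,s_0).
\]
It is compact and definable. By $(b)$ it lies in the manifold of orthonormal pairs in $\R^m$. This manifold has dimension $2m-3$ and carries the contact form $\xi\cdot d\theta$. (If $m=1$, then $E(s_0)$ is empty.) Controlling generic wings through the dimension of such a limit set is the method of \cite{NT}.

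\begin{lemma}\label{lem:dim}
We have $\dim E(s_0)\le m-2$.
\end{lemma}

\begin{proof}
Work in a chart of $M$ at $s_0$. By \eqref{eq:contact}, \eqref{eq:loj} and \eqref{eq:w}, a definable curve of conormal vectors as above, with $(r,s)$ near $(0,s_0)$, satisfies
\begin{equation}\label{eq:iso}
|\xi\cdot\theta'|\le C\big(|s'|+|(r^e)'|\big)
\end{equation}
at all but finitely many points.

Let $(\theta,\xi):[0,1]\to E(s_0)$ be a definable $C^1$ curve. Definable choice gives a definable family of such curves of conormal vectors, indexed by $\varepsilon>0$ and not necessarily continuous, with $(\theta_\varepsilon,\xi_\varepsilon,s_\varepsilon,r_\varepsilon^e)$ everywhere within $\varepsilon$ of $(\theta,\xi,s_0,0)$. By lemma \ref{lem:var}, the integrals of $|\theta_\varepsilon'-\theta'|$, $|s_\varepsilon'|$ and $|(r_\varepsilon^e)'|$ are $O(\varepsilon)$. Integrating \eqref{eq:iso} and letting $\varepsilon\to0$, we get $\xi\cdot\theta'=0$.

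So the contact form vanishes on each cell of an analytic cell decomposition of $E(s_0)$. An integral manifold of a contact form in dimension $2m-3$ has dimension at most $m-2$.
\end{proof}

Let $E$ be a compact definable set of orthonormal pairs, with $\dim E\le m-2$. We say that a subspace $P\subset\R^m$ \emph{avoids} $E$ if there is no $(\theta,\xi)\in E$ with $\theta\in P\subset\xi^\perp$. The subspaces $0$ and $\R^m$ always avoid $E$. For $0<l<m$, the $l$-dimensional subspaces which do not avoid $E$ form a closed definable set of dimension at most
\begin{equation}\label{eq:count}
(m-2)+(l-1)(m-1-l)=l(m-l)-1 .
\end{equation}
Thus generic subspaces avoid $E$.

\begin{proof}[Proof of corollary \ref{cor:wings}]
Suppose that $h^{-1}(t_0)$ is finite. Let $E$ be the union of the sets $E(s)$ over this fibre, so that $\dim E\le m-2$. We show that a wing $W$ is good if its direction $P$ avoids $E$.

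Let $z_i=(r_i\theta_i,t_i)\in S\cap W$ tend to $y_0$, with $\theta_i\to\theta$ and $T_{z_i}S\to T$. The $C^1$ manifold $W$ contains $z_i$ and $(0,t_i)$, so $\theta\in P$.

Suppose that $T$ and $T_{y_0}W$ are not transverse. Then a unit vector $(\xi,0)$ is orthogonal to both, and it is a limit of vectors conormal to $S$ at the points $z_i$. Lifting the $t_i$ to the compact manifold $M$ shows that $(\theta,\xi)\in E$. This is impossible, since $\theta\in P\subset\xi^\perp$.

Hence $W$ is transverse to $S$ near $y_0$, and $T_{z_i}(S\cap W)\to T\cap T_{y_0}W$. Every limit of secants from $z_i$ to points of $Y$ tending to $y_0$ lies in both $T$ and $T_{y_0}W$. So $W$ is good.

For the second assertion, note that $h$ is a Verdier base change at every interior point of $h(M)$. An infinite fibre of $h$ meets the critical locus of $h$ in a set of positive dimension. That locus has dimension at most $p-1$, so the points with an infinite fibre form a subanalytic set of dimension at most $p-2$.
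\end{proof}

\section{Proof of the Optimality Theorem}\label{sect:opt}

The fibre of $\overline S$ over $t=0$ is the plane $z=0$. For $t\ne0$ the fibre is close to this plane, but it has a narrow, steep ridge above the line $\R t$. As $t$ turns around the origin, the tangent planes to the ridge sweep out all directions. This motion needs two parameters.

In this section $\rho=|u|$ and $\tau=|t|$, and $J$ is the rotation of $\R^2$ by $\pi/2$. Put
\[
v=t\cdot u,\quad w=Jt\cdot u,\quad\zeta=\frac{w}{\rho^2},\quad\psi(\zeta)=\frac1{1+\zeta^2},\quad\kappa=\frac{v\,\psi'(\zeta)}{\rho^2}.
\]
By \eqref{eq:sextic}, $S$ is the graph of $\varphi(u,t)=v\,\psi(\zeta)$ over $\{u\neq0\}$.

\subsection{Whitney regularity of the sextic}
Since $|\varphi|\le\rho$, we have $\overline S=S\cup Y$. The two other strata are open half-spaces bounded by $Y$. So only the pair $(S,Y)$ needs checking. Differentiation gives
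\begin{equation}\label{eq:grad}
\nabla_u\varphi=\psi\,t+\kappa\,(Jt-2\zeta u),\qquad\nabla_t\varphi=\psi\,u-\kappa\,Ju .
\end{equation}
The conormal line of $S$ is spanned by $(\xi,\eta)$, where $\xi=(-\nabla_u\varphi,1)$ and $\eta=-\nabla_t\varphi$. In particular $|\xi|\ge1$, and
\[
\xi\cdot x=\varphi-u\cdot\nabla_u\varphi=\kappa w=\rho^2\kappa\zeta .
\]
From $|v|\le\tau\rho$, $|\psi'|\le1$, $|\zeta\psi'|\le\frac12$ and $|\zeta^3\psi'|\le2$ we get
\begin{equation}\label{eq:est}
|\kappa|\le\tau/\rho,\qquad|\kappa\zeta^3|\le2/\rho,\qquad|\nabla_u\varphi-\kappa Jt|\le2\tau .
\end{equation}
The last estimate gives $\tau|\kappa|\le3|\xi|$. Combined with the first two, this yields
\[
\kappa^2\le3|\xi|/\rho,\qquad|\kappa\zeta|^3=\kappa^2|\kappa\zeta^3|\le6|\xi|/\rho^2 .
\]
Therefore, for $|x|\le1$,
\[
|\eta|\le\rho+\rho|\kappa|\le3|x|^{1/2}|\xi|,\qquad|\xi\cdot x|\le2|x|^{4/3}|\xi| .
\]
So $(b)$ holds at every point of $Y$. This proves point (1).

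\subsection{Failure for generic wings}\label{ss:fail}
Fix $\ell\ne0$ and let $W=\{z=\ell\cdot u\}$. Let $n(t,r)$ be the number of points of $S\cap W$ over $t$ with $|x|=r$.

Suppose that $W$ is good. Then near the origin $S\cap W$ is a manifold of dimension $\dim Y+1$, and it is $(b)$-regular along $Y$ at the origin. Condition $(b)$ forbids nonzero conormal vectors of the form $(\lambda x,\eta)$ near the origin. So the map $(t,|x|)$ is a submersion on $S\cap W$ there. For small $\varepsilon$ it is therefore a proper local diffeomorphism over $\{|t|<\varepsilon\}\times(0,\varepsilon)$, and $n(t,r)$ is constant on this set.

For $t=0$ the section is the punctured line $z=\ell\cdot u=0$. Hence $n(0,r)=2$.

Now take $t=\lambda J\ell+\lambda^3\ell$ with $\lambda>0$ small, so that $0<\ell\cdot t<\tau^2$. The points of $W$ over $t$ with $|x|=r$ are given by $u=\rho(e)e$, where $e$ is a unit vector and $\rho(e)=r/\sqrt{1+(\ell\cdot e)^2}$. Such a point lies on $S$ exactly when $e$ is a zero of the odd continuous function
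\[
g_r(e)=(t\cdot e)\,\psi\!\left(\frac{Jt\cdot e}{\rho(e)}\right)-\ell\cdot e .
\]
At $e_0=t/\tau$ we have $g_r(e_0)=\tau-\ell\cdot t/\tau>0$. The vector $e_0$ lies in the open half-circle $\{\ell\cdot e>0\}$. Choose $e_-$ and $e_+$ in this half-circle, on either side of $e_0$. As $r\to0$, we have $g_r(e_\pm)\to-\ell\cdot e_\pm<0$.

For small $r$, the signs of $g_r$ therefore alternate at the six cyclically ordered points
\[
e_-,\quad e_0,\quad e_+,\quad-e_-,\quad-e_0,\quad-e_+ .
\]
So $n(t,r)\ge6$, a contradiction. Together with corollary \ref{cor:wings}, this proves point (2).

\subsection{Limits of tangent hyperplanes at the origin}
Fix $\ell\neq0$. For small $\tau>0$, define $t$ by $Jt=\tau\ell/|\ell|$ and put $\rho=\tau^2/(2|\ell|)$, so that $\rho<\tau$. There is a vector $u$ of length $\rho$ with $w=-\rho^2$ and $v=\rho\sqrt{\tau^2-\rho^2}$. Then $\zeta=-1$ and $\psi'(\zeta)=\frac12$, so
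\[
\kappa Jt=\ell\sqrt{1-\rho^2/\tau^2}.
\]
By \eqref{eq:est}, $\nabla_u\varphi\to\ell$ as $\tau\to0$. Since $(a)$ holds, the tangent hyperplanes converge to $\{z=\ell\cdot u\}$. These hyperplanes are dense among those containing $Y$, and the set of limits is closed. This proves point (3).

\subsection{Counter-examples in the remaining dimensions}
Put $a=d-2$ and $b=m-d-1$. Replace $X$ by its product with $\R^a\times\{0\}\subset\R^a\times\R^b$ in the variables $x$, and with $\R^{p-2}$ in the variables $t$. Take the product stratification and make $\{x=0\}$ a stratum. The result is a Whitney stratification, because $(b)$ along a stratum implies $(b)$ along any submanifold of it.

A generic subspace of $\R^3\times\R^a\times\R^b$ of dimension $2+b$ meets $\R^3\times\R^a$ in a plane. This plane projects isomorphically onto a plane $\{z=\ell\cdot u\}$ of $\R^3$ with $\ell\neq0$. The corresponding linear wing therefore meets the stratum of dimension $p+d$ in a linear copy of $(S\cap W)\times\R^{p-2}$.

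If the wing were good, this set would be a manifold of dimension $p+1$ near the origin, $(b)$-regular along $\{x=0\}$ at the origin. The argument of subsection \ref{ss:fail} excludes this. Theorem \ref{thm:opt} is proved.

\begin{rema}
For the sextic, one blowing-up of the parameter plane restores $(w)$. Indeed \eqref{eq:grad} gives
\[
|\nabla_t\varphi\cdot Jt|=|\psi w-\kappa v|\le4\rho|\xi|,\qquad|\nabla_t\varphi\cdot t|=|\psi v+\kappa w|\le\tfrac32\tau\rho .
\]
These estimates are \eqref{eq:w} for polar coordinates on the $t$-plane.
\end{rema}

\section{Continuity of Local Betti Numbers and Vitushkin Variations}\label{sect:appl}

By theorem \ref{thm:opt}, the local topology of almost every section through a Whitney stratum can jump arbitrarily near one point. We now show that averages over affine sections do not jump.

\begin{defi}[Local Sections]
Let $\BB$ be the closed unit ball of $\R^n$, and fix $k$ with $0\le k\le n-1$. We use two spaces $\mathcal T$ of \emph{tests}, each with its standard finite measure.
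\begin{enumerate}
\item A test of the first kind is an affine $k$-plane $A$ meeting $\BB$. Then $F(y,A)$ is the homeomorphism type of $r^{-1}(X-y)\cap A\cap\BB$ for small $r>0$.
\item A test of the second kind is a pair $A=(D,v)$, where $D$ is a linear $k$-plane and $v\perp D$ is a unit vector. Then $F(y,A)$ is the homeomorphism type of $r^{-1}(X-y)\cap(D+\lambda v)\cap\BB$, where first $r>0$ and then $\lambda>0$ are taken small.
\end{enumerate}
\end{defi}

By Hardt triviality these types are well defined. For $y$ in a small compact ball they are finite in number, and each occurs on a definable set of pairs $(y,A)$. The Betti numbers for tests of the second kind are the directional local Betti numbers of \cite{A}, taken here with closed balls.

\begin{theorem}\label{thm:cont}
Let $Y$ be a stratum of a Whitney stratification of $X$, and let $y_0\in Y$. For either kind of test there are $C,\alpha>0$ such that, for all $y,y'\in Y$ near $y_0$,
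\[
\operatorname{vol}\{A\in\mathcal T:F(y,A)\ne F(y',A)\}\le C|y-y'|^\alpha .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: base change.}
Let $t\mapsto y(t)$ be an analytic parametrization of $Y$ near $y_0$. Pull back the stratification by the submersion $(x,t)\mapsto y(t)+x$, where $x\in\R^n$. The set $\{x=0\}$ is a submanifold of the preimage of $Y$. Making it a stratum gives another Whitney stratification.

Let $h:M\to\R^p$ be a Verdier base change along $\{x=0\}$, and write $y_s=y(h(s))$. Fix $s_0\in M$ and put $E=E(s_0)$. By lemma \ref{lem:dim}, $\dim E\le n-2$.

\emph{Step 2: for almost every $A$, the type $F(y_s,A)$ is constant for $s$ near $s_0$.}
Let $A$ be of the first kind, with direction $D$. We may assume that $A$ misses $0$ and is transverse to $\partial\BB$. We claim that for generic $A$ the strata of $r^{-1}(X-y_s)$ are transverse to $A\cap\BB$ and to $A\cap\partial\BB$, for all $(s,r)$ near $(s_0,0)$ with $r>0$.

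If not, a limit of points of tangency gives a pair $(\theta,\xi)\in E$ with one of the following properties:
\begin{itemize}
\item $c\theta\in A$ for some $c\in(0,1]$, and $D\perp\xi$;
\item $\theta\in A$, and $D$ is orthogonal to a unit vector in the plane spanned by $\theta$ and $\xi$.
\end{itemize}
In each case the planes $A$ concerned form a definable set of dimension at most
\[
(n-2)+1+k(n-1-k)=(k+1)(n-k)-1=\dim\mathcal T-1.
\]
This proves the claim.

By transversality, the sets $r^{-1}(X-y_s)\cap A\cap\BB$ are the fibres of a proper map from a Whitney stratified set to a connected open set of parameters $(s,r)$. This map is a submersion on each stratum, so the isotopy lemma shows that the fibres are all homeomorphic.

Now let $(D,v)$ be of the second kind, and put $L=D+\R v$. By \eqref{eq:count}, for almost every test both $D$ and $L$ avoid $E$. We claim that the same transversality then holds for $D+\lambda v$, for all $(s,r,\lambda)$ near $(s_0,0,0)$ with $r,\lambda>0$.

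A sequence of interior tangencies would give $(\theta,\xi)\in E$ with $\theta\in L$ and $\xi\perp D$. If $\theta\in D$, then $D$ does not avoid $E$. Otherwise $L=D+\R\theta\subset\xi^\perp$, and $L$ does not avoid $E$.

A sequence of tangencies on $\partial\BB$ would give $(\theta,\xi)\in E$ with $\theta\in D$, and a unit vector $\beta_1\xi+\beta_2\theta$ orthogonal to $D$. Its scalar product with $\theta$ shows that $\beta_2=0$. Again $D$ does not avoid $E$.

So the claim holds, and the isotopy lemma applies over the parameters $(s,r,\lambda)$.

\emph{Step 3: continuity.}
Let $G(t,t')\subset\mathcal T$ be the set of tests on which the types at $y(t)$ and $y(t')$ differ, and let $\Delta(t,t')$ be its volume. By Step 2 and dominated convergence, $\Delta(h(s),h(s_0))\to0$ as $s\to s_0$. Since $M$ is compact, $\Delta(t',t)\to0$ whenever $t'\to t$ in $h(M)$. As $\Delta$ satisfies the triangle inequality, it is uniformly continuous on $h(M)\times h(M)$.

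\emph{Step 4: the H\"older estimate.}
View $\mathcal T$ as a compact semialgebraic submanifold of a Euclidean space, possibly with boundary, of dimension $N$. Let $R(t,t')$ be the supremum over $A\in G(t,t')$ of
\[
\min\big(1,\ \operatorname{dist}(A,\partial G(t,t')\cup\partial\mathcal T)\big),
\]
with $R=0$ if $G(t,t')$ is empty. The function $R$ is definable, and
\[
c\,R^N\le\Delta\le C\,R .
\]
The first inequality holds because $G(t,t')$ contains a ball of $\mathcal T$ of radius comparable to $R$. For the second, the sets $\partial G(t,t')\cup\partial\mathcal T$ form a bounded definable family of dimension less than $N$. Each can therefore be covered by $C\varepsilon^{1-N}$ balls of radius $\varepsilon$, uniformly for $\varepsilon\le1$ \cite[Chapter 5]{YC}. Its $\varepsilon$-neighbourhood in $\mathcal T$ thus has volume $O(\varepsilon)$.

By Step 3, $R(t,t')$ tends to $0$ uniformly with $|t-t'|$. Being definable, it is $O(|t-t'|^\alpha)$ for some $\alpha>0$. Hence so is $\Delta$.
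\end{proof}

For $1\le i\le n$, the $i$-th Vitushkin variation of a compact set is, up to a constant, the integral of the number of components of its sections by affine $(n-i)$-planes \cite{YC}. Apply this to $X\cap B(y,r)$, divide by the volume of an $i$-ball of radius $r$, and let $r\to0$. Dominated convergence gives the \emph{local Vitushkin variation}
\[
V_i^{loc}(X,y)=c_{n,i}\int_{\mathcal T}b_0\big(F(y,A)\big)\,dA,
\]
where the tests are of the first kind with $k=n-i$. Replacing $b_0$ by $\chi$ gives the local Lipschitz--Killing invariant.

\begin{coro}
Along each stratum of a Whitney stratification of $X$:
\begin{enumerate}
\item the averaged local Betti numbers $\int_{\mathcal T}b_j(F(y,A))\,dA$ are locally H\"older continuous, and so are the local Vitushkin variations and the local Lipschitz--Killing invariants;
\item the local Betti numbers of \cite{A}, which are the essential suprema of $b_j(F(y,A))$ over tests of the second kind, are lower semicontinuous.
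\end{enumerate}
\end{coro}

\begin{proof}
Locally only finitely many types occur, so the integrands are bounded and (1) follows from theorem \ref{thm:cont}. By the same theorem, a type which occurs with positive measure at $y_0$ also occurs with positive measure at all nearby points of $Y$. This gives (2).
\end{proof}

\end{document}
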